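# Locality of the exact Born–Oppenheimer energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interatomic potentials assume that the energy of a material is a sum of site energies, each depending on a bounded neighbourhood. We prove this for the ground state energy of the many-electron Schrödinger equation with Coulomb forces. With cut-off radius $R$, the error in bulk matter is $O(1/R)$ per atom. We assume no spectral gap, periodicity, small coupling or mean-field approximation. The result follows from a *capacity law*: the binding energy of two parts of any molecule is at most a constant times the capacity of the condenser they form. We also obtain the thermodynamic limit of periodic and disordered crystals with a surface-order error. The key step is a bound on the electrostatic potential that is uniform in the number of nuclei.

## 1. Introduction

### 1.1 Previous results

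Ortner, Thomas and Chen [14] proved that the energy of a linear tight binding insulator is a sum of exponentially localised site energies. Their electrons do not interact, and Coulomb forces are assumed to have been screened. Behind their work, and behind Kohn's nearsightedness principle [8], lies the question whether the energy of the Schrödinger equation itself is local. The best results known to me are the following.

* **Reduced models.** Exponential locality holds for linear tight binding [3, 14], for self-consistent tight binding under a stability hypothesis [18], and for Thomas–Fermi–von Weizsäcker theory [13]. In reduced Hartree–Fock theory, Coulomb screening is known for small perturbations at positive temperature [4, 9]. The lack of screening estimates for disordered Coulomb systems is noted in [2].
* **The many-body problem.** Graf and Schenker [6] bound the Coulomb energy from below by an average of local energies. The thermodynamic limit exists for crystals (Fefferman [5]; Hainzl, Lewin and Solovej [7]) and for random nuclei (Blanc and Lewin [1]). These limit theorems give an error $o(\text{volume})$ and need periodicity or stationarity. They concern confined, grand-canonical electrons and also cover positive temperature.
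* **Excess charge.** Suppose $M$ nuclei of total charge $Z$ bind $N$ electrons. Lieb [10] proved $N<2Z+M$. A 2026 manuscript of OpenAI, as reported in [19], gives $N\le Z+CM$ with a universal constant.

### 1.2 Setting

Fix $\bar z\ge1$ and $0<\delta\le1$. A *molecule* $X$ is a finite set of points $y_1,\dots,y_M\in\mathbb R^3$, at mutual distances at least $\delta$, with integer charges $1\le z_j\le\bar z$. Put $m=\sum_jz_j\delta_{y_j}$ and $Z=\sum_jz_j$. **Unless stated otherwise, constants $C$ depend only on $\bar z$ and $\delta$.**

Let $E_N$ be the bottom of the spectrum of
$$H_N=\sum_{i=1}^N\Big(-\Delta_i-\sum_j\frac{z_j}{|x_i-y_j|}\Big)+\sum_{i<i'}\frac1{|x_i-x_{i'}|}+\sum_{j<j'}\frac{z_jz_{j'}}{|y_j-y_{j'}|}$$
on $\mathcal A_N=\bigwedge^NL^2(\mathbb R^3;\mathbb C^2)$. The *Born–Oppenheimer energy* is the energy of the neutral molecule, $E(X)=E_Z$, with $E(\emptyset)=0$.

For a partition $X=X_1\sqcup X_2$ define
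$$\operatorname{Cap}(X_1,X_2)=\inf\Big\{\int|\nabla\zeta|^2:\ \zeta=1\text{ on }X_1+B_{\delta/4},\ \ \zeta=0\text{ on }X_2+B_{\delta/4}\Big\}.$$
The infimum is over compactly supported Lipschitz functions with values in $[0,1]$. We measure the boundary of a bounded Borel set $\Omega$ by the volume $A(\Omega)=|\partial\Omega+B_1|$.

### 1.3 New results

**Theorem 1 (capacity law).** For every molecule and every partition,
$$|E(X)-E(X_1)-E(X_2)|\le C\operatorname{Cap}(X_1,X_2).$$
In particular, removing one atom changes $E$ by at most $C$, and
$$|E(X)-E(X\cap\Omega)-E(X\setminus\Omega)|\le C\,A(\Omega).$$

Heuristically, capacity is the right measure: two conductors with different work functions gain an energy of this order by exchanging charge.

**Theorem 2 (site energies).** For each $R\ge6$ there is a function $\varepsilon_R(y;X)$, defined for all molecules $X$ and all $y\in X$, with the following properties. It is bounded by $C$, invariant under isometries, and depends only on the nuclei in $B(y,R)$. If
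$$|X+B_r|\le\lambda Mr^{3-d}\qquad\text{for }1\le r\le R,\tag{1.1}$$
then
$$\frac1M\Big|E(X)-\sum_{y\in X}\varepsilon_R(y;X)\Big|\le C\lambda\begin{cases}1/R,&d=3,\\ (\log R)/R,&d=2,\\ 1/\log R,&d=1.\end{cases}$$

The function $\varepsilon_R$ is given explicitly in (7.1). By a covering argument, (1.1) holds when each ball $B(y_j,r)$ contains at least a fixed multiple of $r^d$ nuclei. Thus $d=3$ covers bulk matter, metallic or insulating, ordered or not. The case $d=2$ covers films and sheets. The case $d=1$ covers every connected molecule with bounded bond lengths and $M\ge R$.

**Theorem 3 (local energy and thermodynamic limit).**

(a) Every neutral ground state has an energy density $\mathfrak e\in L^1(\mathbb R^3)$ with $\int\mathfrak e=E(X)$ and $\sup_y\int_{B(y,1)}|\mathfrak e|\le C$, such that for every bounded Borel set $\Omega$,
$$\Big|\int_\Omega\mathfrak e-E(X\cap\Omega)\Big|\le C\,A(\Omega).$$

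(b) Let $\mathcal X$ be a random infinite configuration obeying the same constraints, whose law is invariant under a three-dimensional lattice. Periodic crystals are a special case. There is a number $e$ such that for every bounded Borel set $\Omega$,
$$\big|\mathbf E\,E(\mathcal X\cap\Omega)-e|\Omega|\big|\le C\,A(\Omega).$$
Here $\mathbf E$ averages over $\mathcal X$, and $C$ may also depend on the lattice.

For the last theorem, put $r_0=\delta/1000$ and fix a radial probability density $\eta=h^2$ with $0\le h\in C_c^\infty(B_{r_0})$. Given electron positions, set
$$\omega=\sum_i\delta_{x_i},\qquad\Phi=(m-\omega)*|x|^{-1},\qquad u=\eta*\Phi .$$
We write $\mathbb E$ for expectation under $|\Psi|^2$.

**Theorem 4 (uniform screening).** Let $N\ge Z\ge 1$. Then $E_{N-1}-E_N\le C$. If $H_N$ has a ground state $\Psi$, then
$$\sup_y\mathbb E|u(y)|^3\le C\qquad\text{and}\qquad N\le Z+C(1+\operatorname{diam}X).$$

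For compact pieces of matter, the excess charge is therefore $O(M^{1/3})$ rather than $O(M)$.

**Scope.** Our constants depend on $\bar z$ and $\delta$, so Theorem 4 says nothing about the limit of large nuclear charges. Unlike [14], we estimate energies and not their derivatives, and our rates are not exponential. I do not prove that the rates are optimal.

### 1.4 Method

In Thomas–Fermi theory, the maximum principle bounds the potential from below (Teller's lemma, see [12]). We replace it by a random walk that is absorbed by the electrons, and we remove each electron with the probability that it absorbs the walk. The kinetic cost is a Fisher information, which turns out to be bounded for every configuration. This is a configuration-dependent version of the Benguria–Lieb multiplier method [10].

The potential bound shows that fictitious charges cannot lower the energy by more than a local amount. We use such charges to screen a cut, choosing them by conditioning on the electrons across the cut.

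We also borrow Onsager's smearing of charges, isotropic averaging of a particle's position [17], screening by boundary charges [5, 16], and averaging over tilings [6].

## 2. Notation and standard tools

Operator inequalities are meant as quadratic forms on $H^1$. The one-particle density of a state is $\rho$.

**Electrostatics.** Newton's theorem says that the mean of $|x-\cdot|^{-1}$ over the sphere of radius $s$ about $c$ is $1/\max(s,|x-c|)$. Hence
$$g:=|x|^{-1}-\eta*\eta*|x|^{-1}\quad\text{satisfies}\quad0\le g\le|x|^{-1}1_{|x|<2r_0}.$$
Let $D(f,f')=\iint f(x)f'(x')|x-x'|^{-1}$. This is the inner product of $\dot H^{-1}$, and its norm satisfies $\|\operatorname{div}W\|_D^2\le4\pi\int|W|^2$.

Put $n=\eta*\omega$ and $\sigma=\eta*(m-\omega)=-\Delta u/4\pi$. With $c_\eta=\frac12D(\eta,\eta)$, the total potential energy in $H_N$ equals
$$\tfrac12\|\sigma\|_D^2+\sum_{i<j}g(x_i-x_j)-\sum_ig*m(x_i)-c_\eta\Big(N+\sum_jz_j^2\Big).\tag{2.1}$$

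We use the kernels
$$Y=\frac{e^{-|x|}}{|x|},\qquad k=\frac Y{4\pi},\qquad b=\frac{e^{-|x|}}{1+|x|},\qquad w=\frac{2e^{-|x|/2}}{|x|}.$$
They satisfy $\int k=1$, $\ |x|^{-1}-k*|x|^{-1}=Y$ and $k*Y=\frac12e^{-|x|}$. Moreover $Y+2k*Y\le w$, $\ g\le2Y\le w$, $\ b\le Y$ and $|\nabla\log b|\le2$.

**External charges.** We also replace $m$ by $\mu=m+\kappa-\nu$. Here $\kappa$ is a bounded function of compact support, and $\nu$ is a sum of $|\nu|$ unit masses at distinct points outside $X$. Define $\Phi$, $u$, $H_N(\mu)$ and $E_N(\mu)$ accordingly. The operator $H_N(\mu)$ includes the Coulomb energy of $\mu$, without the self-energies of point charges. Thus
$$H_N(\mu-\delta_x)=H_N(\mu)-\Phi(x),\qquad H_N(\mu+\kappa')=H_N(\mu)+\int\Phi\kappa'+\tfrac12\|\kappa'\|_D^2.\tag{2.2}$$
Put $\Lambda=1+\|\kappa\|_\infty$. The nuclei are $\delta$-separated, so Hardy's inequality near each of them gives
$$w*(m+\kappa)\le-\tfrac12\Delta+C\Lambda.\tag{2.3}$$

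**Two classical theorems** (see [11, Ch. 12] and [15, Ch. XIII]).

* *HVZ theorem.* For $\mu=m+\kappa$ one has $E_N(\mu)\le E_{N-1}(\mu)$. If the inequality is strict, $E_N(\mu)$ is an eigenvalue.
* *Zhislin's theorem.* Every neutral molecule has a ground state.

**Localisation.** If real Lipschitz functions on $\mathbb R^{3N}$ satisfy $\sum_\alpha F_\alpha^2=1$, the IMS formula states
$$\sum_\alpha\langle F_\alpha\Psi,H_NF_\alpha\Psi\rangle=\langle\Psi,H_N\Psi\rangle+\mathbb E\sum_\alpha|\nabla F_\alpha|^2.\tag{2.4}$$
If $\Psi$ is a ground state and $F$ is real, bounded and Lipschitz, symmetric or not, then
$$\langle F\Psi,(H_N-E_N)F\Psi\rangle=\mathbb E|\nabla F|^2.\tag{2.5}$$

**Freezing.** Suppose each particle is given Lipschitz cut-offs with $\chi^2+\chi'^2=1$. For $J\subset\{1,\dots,N\}$ put
$$\Psi_J=\Psi\prod_{i\in J}\chi(x_i)\prod_{i\notin J}\chi'(x_i).$$
The functions $|\Psi_J|^2$ define a joint law for $J$, the positions and the spins. Positions and spins have law $|\Psi|^2$. Given these, each $i$ lies in $J$ independently with probability $\chi(x_i)^2$.

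Call the particles in $J$ *active* and the others *frozen*. Fixing $J$ and the frozen variables, and normalising $\Psi_J$, gives the *conditional wave function*. It is almost surely in $H^1$, and its squared modulus is the conditional law. It retains the antisymmetry of $\Psi$ among active particles that have the same cut-offs.

## 3. Inserting and removing one electron

**Lemma 5 (insertion).** Let $\mu=\mu_+-\nu$, where $\mu_+=m+\kappa$ and $\kappa\ge0$. For every $x$ that is not a point charge of $\mu$, on $\mathcal A_N$,
$$E_{N+1}(\mu)\le H_N(\mu)-\Phi(x)-\tfrac12Y*\omega(x)+w*\mu_+(x)+C.\tag{3.1}$$
Consequently,
$$E_N(\mu_+-\nu)\ge E_{N+|\nu|}(\mu_+)-\sum_{x\in\nu}\big(C+w*\mu_+(x)\big).\tag{3.2}$$

*Proof.* Fix a point $c$ that is not a point charge of $\mu$. Let $\ell=\min(1,\min_j|c-x_j|)$, a symmetric 1-Lipschitz function on $\mathbb R^{3N}$. Take a real, radial, $L^2$-normalised $\varphi\in C_c^\infty(B_{1/2})$ and put $\varphi_\ell(x)=\ell^{-3/2}\varphi((x-c)/\ell)$.

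Let $\Psi\in\mathcal A_N$ be normalised, smooth and compactly supported away from the sets $\{x_j=c\}$. Consider $\Psi(x_1,\dots,x_N)\varphi_\ell(x_{N+1})$, with a fixed spin for the new particle. On its support the new particle is strictly the closest to $c$. The $N+1$ terms of its antisymmetrisation therefore have disjoint supports, and antisymmetrising does not change the normalised energy.

Since $\|\varphi_\ell\|_2=1$ for every $\ell$, the mixed terms in the kinetic energy vanish. The kinetic energy thus increases by at most $C\,\mathbb E\ell^{-2}$. By Newton's theorem, the potential energy of the new electron satisfies
$$-\int\varphi_\ell^2\Phi\le-\Phi(c)+2Y*\mu_+(c).$$
These $\Psi$ are dense in $H^1$, and Hardy's inequality controls $\ell^{-2}$. Hence
$$E_{N+1}(\mu)\le H_N(\mu)-\Phi(c)+2Y*\mu_+(c)+C\ell^{-2}.$$

Average over $c$ with density $k(c-x)$. First,
$$-k*\Phi(x)\le-\Phi(x)+Y*\mu_+(x)-Y*\omega(x).$$
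Next, for $0<s\le1$ we have $\ell^{-2}\le s^{-2}+\sum_j|c-x_j|^{-2}1_{|c-x_j|<s}$. By Newton's theorem, the mean of $Y(\cdot-x)$ over a sphere of radius at most 1 about $x_j$ is at most $3Y(x_j-x)$. So the average of $\ell^{-2}$ is at most $s^{-2}+3s\,Y*\omega(x)$. A small fixed $s$ gives (3.1).

For (3.2), apply (3.1) and (2.2) to the points of $\nu$ one at a time. ∎

Until the end of Proposition 8, let $\mu=m+\kappa$ with $\kappa\ge0$, let $N\ge1$, and write
$$G=H_N(\mu)-E_N(\mu),\qquad I=E_{N-1}(\mu)-E_N(\mu)\ge0.$$
Let $\mathcal A_N^i$ be the space of functions antisymmetric in all particles other than $i$. A superscript $(i)$ means that electron $i$ is omitted. Then
$$H_N=H_{N-1}^{(i)}-\Delta_i-\Phi^{(i)}(x_i).\tag{3.3}$$

**Lemma 6 (one distinguished electron).** On $\mathcal A_N^i$,
$$-\tfrac12\Delta_i+\tfrac12\sum_{j\ne i}Y(x_i-x_j)\le G+C\Lambda,\tag{3.4}$$
$$I-\eta*u(x_i)\le G+C\Lambda.\tag{3.5}$$

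*Proof.* For (3.4), apply (3.1) to the other $N-1$ electrons with $x=x_i$, and use (3.3) and (2.3).

For (3.5), use $H_{N-1}^{(i)}\ge E_{N-1}$ in (3.3). Since $g\ge0$,
$$\Phi^{(i)}(x_i)\le\eta*\eta*\Phi^{(i)}(x_i)+g*\mu(x_i)=\eta*u(x_i)+2c_\eta+g*\mu(x_i).$$
The last term is again absorbed by (2.3). ∎

## 4. Uniform screening

### 4.1 A random walk absorbed by the electrons

In the next lemma, $\nabla$ is the gradient in $(x_1,\dots,x_N)\in\mathbb R^{3N}$.

**Lemma 7.** For $y\in\mathbb R^3$ and integers $t\ge1$ there are positive functions $p_0^t(y),\dots,p_N^t(y)$ of the electron positions, with sum 1 and the following properties. Put $P^t=1-p_0^t$.

1. $p_0^t$ is symmetric, and $p_i^t$ is symmetric in the particles other than $i$.
2. The functions $\sqrt{p_i^t}$ are Lipschitz, and $\sum_{i=0}^N|\nabla\sqrt{p_i^t}|^2\le CP^t$.
3. With $q_i=\sum_{j=1}^Nb(x_i-x_j)\ge1$,
$$u(y)\ge\sum_{i=1}^Np_i^t(y)\big(\eta*u(x_i)-C_0q_i\big)-\epsilon_t.$$
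Here $C_0$ depends only on $\delta$, and $\epsilon_t\to0$ uniformly in the positions.
4. As $t\to\infty$, $P^t$ increases to a function $P$ with $0<P\le1$ and $P\ge k*P$.

*Proof.* For a small constant $c_1>0$ define
$$a_i(y)=c_1\frac{b(y-x_i)}{q_i},\qquad a=\sum_{i=1}^Na_i,\qquad K(y,z)=k(z-y)-\sum_{i=1}^Na_i(y)\eta(z-x_i).$$
Let $\Sigma(y,z)=\sum_ia_i(y)1_{|z-x_i|<1}$. If $|z-x_i|<1$, then
$$b(y-x_i)\le Ck(z-y)\qquad\text{and}\qquad q_i\ge C^{-1}\#\{j:|z-x_j|<1\}.$$
Therefore $\Sigma\le Cc_1k(z-y)$. Fix $c_1$ so that $\|\eta\|_\infty\Sigma\le\frac12k(z-y)$. Then
$$\tfrac12k(z-y)\le K(y,z)\le k(z-y),\qquad\Sigma\le CK,\qquad a(y)+\int K(y,z)\,dz=1.$$

Regard $K$ as an integral operator. Put $a_0=0$, $p_0^0=1$ and $p_i^0=0$ for $i\ge1$, and define
$$p_i^t=a_i+Kp_i^{t-1}\qquad(0\le i\le N).$$
For $t\ge1$ these functions are positive and locally Lipschitz. They sum to 1 and satisfy property 1. Also $P^t=a+KP^{t-1}$.

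*Property 2.* From $|\nabla\log b|\le2$ we get $|\nabla a_i|\le Ca_i$, and hence $|\nabla K|\le C\Sigma$. Thus
$$\sum_{i\ge1}\frac{|\nabla a_i|^2}{a_i}+\int\frac{|\nabla K|^2}K\,dz\le Ca+C\int\Sigma\,dz\le Ca.$$
Let $\mathcal J^t=\sum_{i=0}^N|\nabla p_i^t|^2/p_i^t$ and $\mathcal J^0=0$. By Cauchy–Schwarz, omitting terms that vanish identically,
$$\frac{|\nabla p_i^t|^2}{p_i^t}\le\frac{|\nabla a_i|^2}{a_i}+\int\frac{|p_i^{t-1}\nabla K+K\nabla p_i^{t-1}|^2}{Kp_i^{t-1}}\,dz.$$
Sum over $0\le i\le N$. The mixed terms cancel because $\sum_i\nabla p_i^{t-1}=0$. We obtain
$$\mathcal J^t\le Ca+K\mathcal J^{t-1}.$$
Comparison with the recursion for $P^t$ gives $\mathcal J^t\le CP^t$, with the same constant for all $t$.

*Property 3.* We have $u=k*u+Y*\eta*(\mu-\omega)$, where $\mu\ge0$ and $Y*\eta\le Cb$. Since $b(y-x_i)=a_i(y)q_i/c_1$,
$$u\ge Ku+\sum_ia_i\big(\eta*u(x_i)-C_0q_i\big).$$
Iterate $t$ times. The remainder satisfies
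$$K^tu\ge-N\|k^{*t}*\eta*|x|^{-1}\|_\infty=:-\epsilon_t.$$
By Fourier transformation, $\epsilon_t\le CN\int|\xi|^{-2}(1+|\xi|^2)^{-t}d\xi\to0$.

*Property 4.* The sums $P^t=\sum_{s<t}K^sa$ increase to a solution of $P=a+KP$ with $0<P\le1$. Finally,
$$k*P=KP+\sum_ia_i\,\eta*P(x_i)\le KP+a=P.\qquad∎$$

**Proposition 8.** For every $y$, on $\mathcal A_N$,
$$(I-C_1\Lambda)P(y)-u(y)\le C\,G.\tag{4.1}$$
In particular, $-u(y)\le C(G+\Lambda)$.

*Proof.* Since $q_i\le1+\sum_{j\ne i}Y(x_i-x_j)$, Lemma 6 gives
$$I-\eta*u(x_i)+C_0q_i\le(1+2C_0)G+C\Lambda\qquad\text{on }\mathcal A_N^i.$$
For normalised $\Psi\in\mathcal A_N$, apply this to $\sqrt{p_i^t(y)}\,\Psi$ and sum over $i\ge1$. We may add the $G$-term with $i=0$ on the right, because $G\ge0$ on $\mathcal A_N$. By (2.4) and Lemma 7,
$$I\,\mathbb EP^t(y)-\mathbb Eu(y)-\epsilon_t\le(1+2C_0)\langle\Psi,G\Psi\rangle+C_1\Lambda\,\mathbb EP^t(y).$$
Let $t\to\infty$. ∎

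### 4.2 Proof of Theorem 4

Now take $\mu=m$, so that $\Lambda=1$.

**Ionisation energy.** Suppose $I>C_1$. By HVZ there is a ground state, and (4.1) gives $\mathbb Eu\ge(I-C_1)\mathbb EP$.

The function $v=k*\mathbb EP$ is continuous and positive, and $-\Delta v=\mathbb EP-v\ge0$. By the minimum principle, $\mathbb EP(y)\ge v(y)\ge c'/|y|$ for $|y|\ge1$, with some $c'>0$. By Newton's theorem, the mean of $\mathbb Eu$ over the sphere $|y|=r$ is $(Z-N+o(1))/r$. Hence $N<Z$.

So $I\le C_1$ whenever $N\ge Z$. Together with monotonicity in $N$, this gives
$$E_N\ge E(X)-C(N-Z)_+\qquad\text{for all }N\ge0.\tag{4.2}$$

**The potential.** Let $N\ge Z$. Averaging (3.1) against $\eta(x-y)$ gives $u(y)\le G+E_N-E_{N+1}+C\le G+C$. With Proposition 8, we have $\pm u(y)\le C(G+1)$.

Testing $4\pi n=4\pi\eta*m+\Delta u$ against a smooth cut-off equal to 1 on $B(y,2)$ then gives $\omega(B(y,1))\le C(G+1)$.

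Let $\Psi$ be a ground state. By (2.5), every symmetric bounded Lipschitz function $F$ satisfies
$$\mathbb E[F^2V]\le C\,\mathbb E\big[F^2+|\nabla F|^2\big]\qquad\text{for }V\in\{u(y),\,-u(y),\,\omega(B(y,1))\}.\tag{4.3}$$
The choice $F=1$ gives
$$\rho(B(y,1))\le C.\tag{4.4}$$
For $F=(\pm u(y))_+$ we have $|\nabla F|^2\le C\sum_i(1+|x_i-y|)^{-4}$, which has bounded mean by (4.4). Hence $\mathbb E|u(y)|^3\le C\,\mathbb Eu(y)^2+C$, and so
$$\mathbb E|u(y)|^3\le C.\tag{4.5}$$

**Further local bounds.** The choice $F=\sqrt{n(y)}$ has $|\nabla F|^2\le\sum_i|\nabla h(y-x_i)|^2$. It gives
$$\mathbb En(y)^2+\big|\mathbb E[n(y)u(y)]\big|\le C\rho(B(y,r_0)).\tag{4.6}$$

Define the kinetic density $\mathfrak t$ and the short-range repulsion density $\mathfrak p$ by
$$\int f\,\mathfrak t=\sum_i\int f(x_i)|\nabla_i\Psi|^2,\qquad\int f\,\mathfrak p=\mathbb E\sum_{i\ne j}f(x_i)g(x_i-x_j).$$
For bounded Lipschitz $f$, apply (3.4) to $f(x_i)\Psi$, use (2.5), and sum over $i$. This gives the first bound below. The second follows from the first, Hardy's inequality and (4.4):
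$$\int f^2(\mathfrak t+\mathfrak p)\le C\int\rho\,(f^2+|\nabla f|^2),\qquad g*\rho\le C.\tag{4.7}$$

**Excess charge.** Suppose $X\subset B_R$ with $R\ge1$. By (4.5), $|\mathbb E\int\varphi\sigma|\le C\|\Delta\varphi\|_1$ for $\varphi\in C_c^\infty$. Cut-offs at scale $R$ give
$$\rho(B_{5R})\le Z+CR,\qquad\rho(B_{5R}\setminus B_{4R})\le CR.$$

Let $f$ be radial, rising linearly from 0 at $|x|=4R$ to 1 at $|x|=5R$, and constant otherwise. Put $\mathcal Q=\sum_if(x_i)^2$. It remains to show that $\mathbb E\mathcal Q\le CR$.

Take a smooth cut-off $\varphi$ at scale $R$, equal to 1 on $B_{2R}$ and supported in $B_{3R}$. For $|x_i|\ge4R$, Newton's theorem gives
$$\Phi^{(i)}(x_i)\le\int\frac{\varphi(y)\sigma(y)}{|x_i-y|}\,dy-\sum_{j\ne i}\frac{f(x_j)^2}{|x_i-x_j|}.$$
Integrating by parts twice bounds the integral by $U/|x_i|$, where $U=CR^{-2}\int_{B_{3R}}|u|$. By (4.5), $\mathbb EU^2\le CR^2$.

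By (3.3), $G\ge-\Phi^{(i)}(x_i)$ on $\mathcal A_N^i$. Apply (2.5) with $F=f(x_i)\min(|x_i|,T)^{1/2}$, for which $|\nabla F|^2\le CR^{-1}1_{|x_i|>4R}$. Sum over $i$, let $T\to\infty$, and use $|x_i|+|x_j|\ge|x_i-x_j|$ as in [10]. The result is
$$\tfrac12\mathbb E(\mathcal Q^2-\mathcal Q)\le\mathbb E[U\mathcal Q]+C+C\,\mathbb E\mathcal Q.$$
Hence $\mathbb E\mathcal Q^2\le CR^2$. ∎

## 5. A variational principle with fictitious charges

**Proposition 9.** Let $X$ be a molecule, $N\ge0$, and $\tau$ a bounded real function of compact support. On $\mathcal A_N$,
$$H_N+D(\sigma,\tau)+\tfrac12\|\tau\|_D^2\ \ge\ E(X)-C\int(|\tau|+\tau^2)-C(N-Z)_+.$$

*Proof.* Since $\|\eta*\tau\|_D\le\|\tau\|_D$, the left side is at least $H_N(m+\eta*\tau)$, by (2.2).

*Negative part.* Put $\mu=m+\eta*\tau_+$, and let $\nu$ be a Poisson process with intensity $\eta*\tau_-$. Its pair correlation is the product of the intensities, so the average of $H_N(\mu-\nu)$ is exactly $H_N(m+\eta*\tau)$. Apply (3.2). The average of the sum appearing there is
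$$\int\tau_-\big(C+\eta*w*m+\eta*\eta*w*\tau_+\big)\le C\int(|\tau|+\tau^2).$$

*Positive part.* Fix any $N'$. For $t\ge0$ put
$$\tau_t=\min(\tau_+,t),\qquad\mu_t=m+\eta*\tau_t,\qquad e(t)=E_{N'}(\mu_t).$$
Let $N''\le N'$ be the least integer with $E_{N''}(\mu_t)=e(t)$. Either $N''=0$, or HVZ provides a ground state. In both cases $\mathbb Eu\ge-C(1+t)$ in that state, trivially or by Proposition 8.

Use it as a trial state for $\mu_s$ with $s<t$. By (2.2),
$$e(s)\le E_{N''}(\mu_s)\le e(t)+C(1+t)\int(\tau_t-\tau_s)+\tfrac12\|\tau_t-\tau_s\|_D^2.$$
The last term is $O((t-s)^2)$, with a constant depending on the support of $\tau$. Sum over a partition of $[0,\|\tau_+\|_\infty]$ and let its mesh tend to zero:
$$E_{N'}(m)\le E_{N'}(\mu)+C\int_0^\infty(1+t)\,|\{\tau>t\}|\,dt\le E_{N'}(\mu)+C\int(|\tau|+\tau^2).$$

Take $N'=N+|\nu|$ and use (4.2). The mean of $|\nu|$ is $\int\tau_-$, which completes the proof. ∎

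## 6. Proof of the capacity law

### 6.1 Cut-offs

Let $\zeta_0$ be admissible for $\operatorname{Cap}(X_1,X_2)$, and put $\mathcal C=\int|\nabla\zeta_0|^2$. Let $\zeta(x)$ be the mean of $\zeta_0$ over $B(x,\delta/8)$. Then:

* $\zeta=1$ on $X_1+B_{\delta/8}$, and $\zeta=0$ on $X_2+B_{\delta/8}$.
* $|\nabla\zeta|\le24/\delta$, so $\zeta$ changes by at most $0.024$ over a distance $r_0$.
* By Jensen's inequality and (4.4), the density $\rho'$ of any neutral ground state satisfies
$$\int(1+\rho')|\nabla\zeta|^2\le C\mathcal C.\tag{6.1}$$

For $\alpha\ne\beta$ define the ramp $\zeta_{\alpha,\beta}=\min\big(1,(\frac{\zeta-\alpha}{\beta-\alpha})_+\big)$. It equals 0 where $\zeta=\alpha$ and 1 where $\zeta=\beta$. Put
$$\chi_1=\sin\big(\tfrac\pi2\zeta_{0.4,\,0.6}\big),\qquad\chi_2=\cos\big(\tfrac\pi2\zeta_{0.4,\,0.6}\big),\qquad\theta_a=\chi_a^2\quad(a=1,2).$$

Let $m_a$ and $Z_a$ be the nuclear measure and total charge of $X_a$. Let $\Psi,\Psi_1,\Psi_2$ be neutral ground states of $X,X_1,X_2$. Denote their densities by $\rho,\rho_1,\rho_2$ and their mean potentials $\mathbb Eu$ by $v,v_1,v_2$. By (4.5), these potentials are bounded by $C$.

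**Lemma 10.** Each of the following is at most $C\mathcal C$:
$$\int(1-\zeta)^2(\eta*\rho_1+|\nabla v_1|^2),\qquad\int\zeta^2(\eta*\rho_2+|\nabla v_2|^2),$$
$$\rho_1(\zeta\le0.95),\qquad\rho_2(\zeta\ge0.05),\qquad\rho(0.05\le\zeta\le0.95).$$

*Proof.* Let $(\psi,v',\rho')$ be one of
$$(1-\zeta,\,v_1,\,\rho_1),\qquad(\zeta,\,v_2,\,\rho_2),\qquad(\zeta(1-\zeta),\,v,\,\rho).$$
Wherever $\psi\ne0$ we have $\Delta v'=4\pi\eta*\rho'$. Choose a constant $B$ with $1\le v'+B\le C$, and test against $\psi^2(v'+B)$.

This test function is a constant plus an element of $\dot H^1$, and $\int\Delta v'=0$ by neutrality. So there is no boundary term, and
$$\int\psi^2\big(4\pi(v'+B)\,\eta*\rho'+|\nabla v'|^2\big)=-2\int\psi(v'+B)\nabla\psi\cdot\nabla v'.$$
Cauchy–Schwarz gives $\int\psi^2(\eta*\rho'+|\nabla v'|^2)\le C\mathcal C$. The last three bounds follow because $\psi$ is bounded below within distance $r_0$ of the sets in question. ∎

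### 6.2 Gluing

We prove
$$E(X)\le E(X_1)+E(X_2)+C\mathcal C.\tag{6.2}$$

**The interaction.** The product $\Psi_1\otimes\Psi_2$, which is not antisymmetric, has energy $E(X_1)+E(X_2)+D(m_1-\rho_1,m_2-\rho_2)$. By the definition of $g$,
$$D(m_1-\rho_1,m_2-\rho_2)\le\frac1{4\pi}\int\nabla v_1\cdot\nabla v_2+\iint g(x-x')\rho_1(x)\rho_2(x').$$
If $g(x-x')\ne0$, then $\zeta(x)\le0.95$ or $\zeta(x')\ge0.05$. So the last term is at most $C\mathcal C$, by (4.7) and Lemma 10.

In the first term insert $1=\theta_1+\theta_2$. Integration by parts gives
$$\int\theta_1\nabla v_1\cdot\nabla v_2=-\int v_1\big(4\pi\theta_1\,\eta*\rho_2+\nabla\theta_1\cdot\nabla v_2\big).$$
Here $|v_1|\le C$, and $\zeta\ge0.4$ on the support of $\theta_1$. By Lemma 10 and Cauchy–Schwarz, the expression is at most $C\mathcal C$. The term with $\theta_2$ is treated in the same way, with the indices exchanged.

**The Pauli principle.** Apply freezing to $\Psi_1\otimes\Psi_2$. Use the active cut-off $\sin(\frac\pi2\zeta_{0.6,\,0.7})$ for the first group and $\sin(\frac\pi2\zeta_{0.4,\,0.3})$ for the second. The frozen cut-offs are the corresponding cosines. The IMS error is at most $C\mathcal C$ by (6.1). The mean number of frozen electrons is at most $C\mathcal C$ by Lemma 10.

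Fix the frozen electrons, and let $\nu$ be their configuration. The active electrons of the two groups occupy disjoint regions. So the conditional wave function can be antisymmetrised without changing its energy. By (3.2), its expectation of $H_{Z-|\nu|}(m-\nu)$ is at least
$$E(X)-\sum_{x\in\nu}\big(C+w*m(x)\big).$$
The only remaining part of $H_Z$ is the kinetic energy of the frozen electrons. By (2.3), it absorbs the terms $w*m$ at a cost $C$ per frozen electron. This proves (6.2).

### 6.3 Cutting

Define the energy density of $\Psi$ by
$$\mathfrak e=\mathfrak t+\frac1{8\pi}\mathbb E|\nabla u|^2+\tfrac12\mathfrak p-\rho\;g*m-c_\eta\Big(\rho+\sum_jz_j^2\,\eta(\cdot-y_j)\Big).$$
By (2.1), $\int\mathfrak e=E(X)$. We prove
$$E(X_a)\le\int\theta_a\mathfrak e+C\mathcal C\qquad(a=1,2).\tag{6.3}$$

**Step 1: the field near the cut.** Define the compact sets
$$S=\{0.3\le\zeta\le0.7\},\qquad S'=\{0.2\le\zeta\le0.8\}.$$
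For every electron configuration and every compactly supported Lipschitz function $\psi$, integration by parts gives
$$\int\psi^2|\nabla u|^2\le4\int|\nabla\psi|^2u^2-2\int\psi^2u\,\Delta u.\tag{6.4}$$
Take $\psi=\zeta_{0.1,\,0.2}\,\zeta_{0.9,\,0.8}$. It equals 1 on $S'$, and $\Delta u=4\pi n$ on its support. By Lemma 10, $\int\psi(y)^2\rho(B(y,r_0))\,dy\le C\mathcal C$. Hence (4.5)–(4.7) and (6.1) give
$$\mathbb E\int_{S'}\big(|\nabla u|^2+n+n^2\big)+\int_{S'}\mathfrak t\le C\mathcal C.\tag{6.5}$$

**Step 2: the charge left on the cut.** Apply freezing to $\Psi$ with the cut-offs $\chi_1,\chi_2$. Thus electron $i$ gets label $a$ with probability $\theta_a(x_i)$. Let $\omega_a$ be the configuration of the $N_a$ electrons with label $a$. Put
$$\sigma_a=\eta*(m_a-\omega_a),\qquad W=-\frac{\nabla u}{4\pi},\qquad s_a=\sigma_a-\operatorname{div}(\theta_aW).$$
Since $\operatorname{div}W=\sigma_1+\sigma_2$, we have $s_1=-s_2$. Explicitly,
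$$s_a=\theta_an-\eta*\omega_a-\nabla\theta_a\cdot W.$$
This vanishes outside $S$, where all electrons within distance $r_0$ have the same, deterministic, label. On $S$ it is bounded by $n+C|\nabla\zeta||\nabla u|$. Moreover $\theta_1$ has compact support, so $\int s_1=Z_1-N_1=N_2-Z_2$. By (6.5) and (6.1),
$$\mathbb E\int(|s_a|+s_a^2)+\mathbb E|N_a-Z_a|\le C\mathcal C.\tag{6.6}$$

**Step 3: one side predicts this charge.** The Coulomb norm of $s_a$ need not be small. We show that $s_a$ is almost determined, in that norm, by either side alone.

Let $\xi_1=\zeta_{0.7,\,0.8}$ and $\xi_2=\zeta_{0.3,\,0.2}$. Both vanish on $S$. Write $\operatorname{div}(\theta_aW)=\alpha_a+\beta_a$, where
$$\alpha_a=-\frac{\Delta(\xi_au)}{4\pi},\qquad\beta_a=\operatorname{div}\Big((\theta_a-\xi_a)W+\frac{u\nabla\xi_a}{4\pi}\Big).$$
The vector field in $\beta_a$ is supported in $S'$. So (6.5) and (4.5) give
$$\mathbb E\|\beta_a\|_D^2\le C\mathcal C.\tag{6.7}$$

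Let $\Pi$ be the orthogonal projection of $\dot H^{-1}$ onto the closure of $L^2(S)$. For $f\in L^2(S)$ we have $D(\alpha_a,f)=\int\xi_auf=0$. Hence $\Pi\alpha_a=0$, and
$$\Pi\sigma_2=s_2+\Pi\beta_2.$$

Let $\mathcal F$ be generated by the labels and by the positions and spins of the electrons with label 2. Define
$$\tau=\mathbb E[s_2\mid\mathcal F].$$
This is a bounded function supported in $S$. By Jensen's inequality and (6.6),
$$\mathbb E\int(|\tau|+\tau^2)\le C\mathcal C.\tag{6.8}$$
A conditional expectation is the best mean-square approximation in any Hilbert norm, and $\Pi\sigma_2$ is $\mathcal F$-measurable. Therefore
$$\mathbb E\|s_1+\tau\|_D^2=\mathbb E\|s_2-\tau\|_D^2\le\mathbb E\|s_2-\Pi\sigma_2\|_D^2\le\mathbb E\|\beta_2\|_D^2\le C\mathcal C.$$
Since $\alpha_1$ is orthogonal to $s_1+\tau$,
$$\|\sigma_1+\tau\|_D^2=\|\operatorname{div}(\theta_1W)\|_D^2+2D(\beta_1,s_1+\tau)+\|s_1+\tau\|_D^2.$$
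Using (6.7) and $\theta_1^2\le\theta_1$, we conclude that
$$\tfrac12\mathbb E\|\sigma_1+\tau\|_D^2\le\frac1{8\pi}\mathbb E\int\theta_1|\nabla u|^2+C\mathcal C.\tag{6.9}$$

**Step 4: the trial state.** Given $\mathcal F$, both $\tau$ and $N_1$ are fixed. Apply Proposition 9 to the molecule $X_1$ and the conditional wave function, and then average. By (2.1), (6.6) and (6.8),
$$E(X_1)\le T_1+\tfrac12\mathbb E\|\sigma_1+\tau\|_D^2+\mathbb E\,V_1+C\mathcal C.$$
Here $V_1$ denotes the last three terms of (2.1) for the charges $m_1,\omega_1$, and $T_1$ is the mean kinetic energy of the electrons with label 1.

For the kinetic energy,
$$T_1=\sum_i\|\nabla_i(\chi_1(x_i)\Psi)\|^2\le\int\theta_1\mathfrak t+\int_S\mathfrak t+2\int\rho|\nabla\chi_1|^2\le\int\theta_1\mathfrak t+C\mathcal C.$$
Next, $\theta_1(x_i)\theta_1(x_j)\le\theta_1(x_i)$, and $\theta_1$ equals 1 near $X_1$ and 0 near $X_2$. Thus
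$$\mathbb E\,V_1\le\int\theta_1\Big(\tfrac12\mathfrak p-\rho\;g*m-c_\eta\rho-c_\eta\sum_jz_j^2\,\eta(\cdot-y_j)\Big).$$
Together with (6.9), this proves (6.3) for $a=1$. Exchanging the labels in Steps 3 and 4 proves it for $a=2$.

### 6.4 Conclusion

Adding the two inequalities (6.3) gives $E(X_1)+E(X_2)\le E(X)+C\mathcal C$. Combine this with (6.2) and minimise over $\zeta_0$. This proves the capacity law.

Since $\int\theta_1\mathfrak e=E(X)-\int\theta_2\mathfrak e$, the same inequalities also give
$$\Big|\int\theta_1\mathfrak e-E(X_1)\Big|\le C\mathcal C.\tag{6.10}$$

For the special cases in Theorem 1, let $\varphi_j$ be a cut-off equal to 1 on $B(y_j,\delta/4)$, supported in $B(y_j,\delta/2)$, with $|\nabla\varphi_j|\le C$. The choice $\zeta_0=\varphi_j$ shows that removing one atom changes $E$ by at most $C$. In particular, $|E(X)|\le CM$.

Any compactly supported Lipschitz function $f:\mathbb R^3\to[0,1]$ becomes admissible for the partition $(X\cap\Omega,X\setminus\Omega)$ after the correction
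$$f^\Omega=f+\sum_j\varphi_j\,\big(1_\Omega(y_j)-f\big).\tag{6.11}$$
For $f=(1-\operatorname{dist}(\cdot,\Omega))_+$, the function $f^\Omega$ has bounded gradient and equals $1_\Omega$ outside $\partial\Omega+B_2$. Hence $\mathcal C\le C\,A(\Omega)$. Theorem 1 is proved. ∎

## 7. Site energies and the thermodynamic limit

### Proof of Theorem 2

Let $L=R/3$ and $Q_L=[0,L)^3$. On isometries $\gamma x=Ox+t$, let $d\gamma$ be the product of normalised Haar measure on $O(3)$ and Lebesgue measure. Define
$$\varepsilon_R(y;X)=\frac1{L^3}\int_{\{\gamma:\ y\in\gamma Q_L\}}\frac{E(X\cap\gamma Q_L)}{\#(X\cap\gamma Q_L)}\,d\gamma.\tag{7.1}$$
This is the mean energy per atom of an isolated neutral cluster cut out around $y$. It is bounded, invariant under isometries, and depends only on $X\cap B(y,R)$.

The sum $\sum_y\varepsilon_R(y;X)$ is the mean of $\sum_QE(X\cap Q)$ over a randomly translated and rotated tiling by cubes $Q$ of side $L$. For a fixed tiling, remove the occupied cubes one at a time. Since $\operatorname{Cap}$ is increasing in its second argument, Theorem 1 gives
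$$\Big|E(X)-\sum_QE(X\cap Q)\Big|\le C\sum_{Q\text{ occupied}}\operatorname{Cap}(X\cap Q,X\setminus Q).$$

Put $\mathsf d(x)=\operatorname{dist}(x,X)$ and $\ell=\min(L,1+\mathsf d)$. For an occupied cube $Q$, let $\zeta_Q$ be the correction (6.11), with $\Omega=Q$, of the function $(1-\operatorname{dist}(\cdot,Q)/\ell)_+$. It is supported within distance $L$ of $Q$, hence in $\{\mathsf d<R\}$. It satisfies
$$|\nabla\zeta_Q|\le C\ell^{-1}\,1_{\operatorname{dist}(\cdot,\partial Q)<3\ell}.$$

Let $\xi:\mathbb R^3\to[0,1]$ be Lipschitz and equal to 1 on $X+B_1$. Use $\xi\zeta_Q$ as the test function for $Q$. Each point $x$ lies in the supports of a bounded number of the $\zeta_Q$. The mean number of cubes with $\operatorname{dist}(x,\partial Q)<3\ell(x)$ is at most $C\ell(x)/L$. Averaging over tilings yields, for every molecule,
$$\Big|E(X)-\sum_y\varepsilon_R(y;X)\Big|\le C\int|\nabla\xi|^2+\frac CR\int_{\mathsf d<R}\frac{\xi^2}{1+\mathsf d}.\tag{7.2}$$

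Split the integrals dyadically in $\mathsf d$ and use (1.1).

* For $d=3$, take $\xi=1$. The last integral is at most $C\lambda M$.
* For $d=2$, take $\xi=1$. It is at most $C\lambda M\log R$.
* For $d=1$, take $\xi=\min\big(1,(1-2\log\mathsf d/\log R)_+\big)$. The two terms in (7.2) are at most $C\lambda M/\log R$ and $C\lambda MR^{-1/2}$. ∎

### Proof of Theorem 3

(a) The bound $\int_{B(y,1)}|\mathfrak e|\le C$ follows from (4.4)–(4.7). For the field term, use (6.4) with a cut-off at unit scale.

Take $\zeta_0=f^\Omega$ with $f=(1-\operatorname{dist}(\cdot,\Omega))_+$. Then $\mathcal C\le C\,A(\Omega)$, and $\theta_1=1_\Omega$ outside $\partial\Omega+B_3$. The local bound gives $\int|\theta_1-1_\Omega||\mathfrak e|\le C\,A(\Omega)$. Now apply (6.10).

(b) Let $Q_n$ be a block of $n\times n\times n$ lattice cells. Let $e$ be a limit point of the bounded sequence $\mathbf E\,E(\mathcal X\cap Q_n)/|Q_n|$.

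First let $\Omega$ be a finite union of cells. Let $T_n$ be the set of lattice vectors $t$ with $\Omega+t\subset Q_n$. Then $\#T_n=n^3+O(n^2)$, where $O(\cdot)$ may depend on $\Omega$. Moreover,
$$\sum_{t\in T_n}1_{\Omega+t}=\frac{|\Omega|}{|Q_1|}\,1_{Q_n}$$
outside a layer of bounded thickness along $\partial Q_n$, where both sides are bounded independently of $n$.

Integrate against the energy density of the molecule $\mathcal X\cap Q_n$. Apply (a) to each set $\Omega+t$ and to $Q_n$. For every realisation,
$$\Big|\sum_{t\in T_n}E\big(\mathcal X\cap(\Omega+t)\big)-\frac{|\Omega|}{|Q_1|}E(\mathcal X\cap Q_n)\Big|\le Cn^3A(\Omega)+O(n^2).$$
Take expectations, use stationarity, and divide by $n^3$. Passing to the limit along the subsequence that defines $e$ proves the claim for unions of cells.

For general $\Omega$, replace it by the union $\Omega'$ of the cells that meet it. Then $A(\Omega')\le C\,A(\Omega)$. The volume and the number of nuclei change by at most $C\,A(\Omega)$. By Theorem 1, each added nucleus changes the energy by at most $C$. ∎
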